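\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

\title{Explicit Hodge generic hypersurfaces over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth hypersurface is Hodge generic if its Mumford-Tate group is that of a very general hypersurface of the same dimension and degree. Baldi, Binyamini and Urbanik recently proved that Hodge generic hypersurfaces exist over number fields, and raised the problem of certifying that a given hypersurface is Hodge generic. We give explicit examples with integer coefficients in every dimension $n\geq 1$ and degree $d\geq 3$. More generally, if a form $F$ with integer coefficients and the Fermat form $\Phi$ span a pencil with large monodromy, we show that $q\Phi+F=0$ is Hodge generic for every integer $q$ beyond an explicit bound, polynomial in the height of $F$. The proof compares the number of Gamma values needed to express the periods of the Fermat hypersurface with the codimension of a Mumford-Tate subdomain, and then applies the method of $G$-functions. It does not assume that Hodge classes are algebraic or absolute.
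\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the results}\label{sec: statements}

Let $X$ be a polarized smooth complex projective variety of dimension $n\geq 1$, and let $V=V(X)$ be the dual of the primitive cohomology $H^n_{prim}(X,\QQ)$. We write $G$ for the identity component of the subgroup of $GL(V)$ that preserves the cup product. It is a symplectic group for odd $n$ and a special orthogonal group for even $n$. Let $\eta_X$ be the endomorphism of $V_\CC$ that acts on the dual of $H^{p,n-p}_{prim}$ as multiplication by $n/2-p$. The Hodge group $\Hg(X)$ is the smallest algebraic subgroup of $GL(V)$ defined over $\QQ$ whose complexified Lie algebra contains $\eta_X$. It is a connected reductive subgroup of $G$, and together with the scalars it generates the Mumford-Tate group of $V$.

Suppose that $X$ is a hypersurface of degree $d\geq 3$. We leave aside cubic surfaces, whose Hodge group is always trivial. In all other cases a very general $X$ has $\Hg(X)=G$, and a hypersurface with this property is called \emph{Hodge generic}. The remaining hypersurfaces form a countable union of proper subvarieties of the parameter space, which for all one knows at first could contain every point defined over $\overline{\QQ}$. That it does not is a recent theorem of Baldi, Binyamini and Urbanik \cite[Theorem 1.3]{BBU}, valid for any family over a number field. Their argument shows that among several suitably chosen points at least one is Hodge generic, but it does not say which one. They ask whether certifiably Hodge generic points can be produced, and remark that they know of no method for certifying that a given hypersurface is Hodge generic \cite[\S 1.2]{BBU}.

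The purpose of this paper is to give such a method, and to use it to write down a Hodge generic hypersurface over $\QQ$ in each dimension and degree.

\begin{mainthm}\label{thm A}
Let $n\geq 1$ and $d\geq 3$, with $(n,d)\neq(2,3)$. For every integer $q$ with
\[
|q| \ \geq \ 2^{2^{d^{5n+11}}},
\]
the hypersurface
\[
q\,(x_0^d+x_1^d+\cdots+x_{n+1}^d) \, + \, \bigl(x_0+2^{d-1}x_1+\cdots+2^{(n+1)(d-1)}x_{n+1}\bigr)^d \ = \ 0
\]
in $\mathbb{P}^{n+1}$ is smooth and Hodge generic.
\end{mainthm}

We deduce this from a criterion that applies to most pencils through the Fermat hypersurface. Put $\Phi=x_0^d+\cdots+x_{n+1}^d$. For a polynomial $F$, let $\|F\|$ be the sum of the absolute values of its coefficients. Say that a family has \emph{large monodromy} if the Zariski closure of its monodromy group on $V$ contains $G$.

\begin{mainthm}\label{thm B}
Let $n$ and $d$ be as in Theorem \ref{thm A}. Let $F\in\ZZ[x_0,\ldots,x_{n+1}]$ be a form of degree $d$ and let $q$ be an integer. Assume that:
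\begin{itemize}
\item[(i)] the pencil $\Phi+zF=0$ has large monodromy;
\item[(ii)] $|q|\geq (2\|F\|)^{\kappa}$, where $\kappa=2^{d^{5n+10}}$.
\end{itemize}
Then the hypersurface $q\Phi+F=0$ is smooth and Hodge generic.
\end{mainthm}

Condition (i) holds for Lefschetz pencils (\cite[\S 4.4]{De80}, \cite{Be86}). In particular it holds if the discriminant of $\Phi+zF$ has $(n+2)(d-1)^{n+1}$ distinct roots $z$. This can be checked by a finite computation, and it is true for all $F$ outside a proper Zariski closed set. The forms certified by Theorem \ref{thm B} are therefore Zariski dense, and they meet every congruence class of forms with integer coefficients. For a fixed pencil, the theorem replaces the set of integers of density one obtained in \cite{BBU} by the complement of an explicit finite set. We have made no effort to optimize $\kappa$.

The essential property of the Fermat hypersurface is that its periods generate a field of small transcendence degree. If one does not ask for explicit constants, this is all that is needed. Let
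\[
a \ := \ \sum_{p>n/2} h^{p,n-p}_{prim}, \qquad h \ := \ \dim V-2a,
\]
and set
\begin{equation}\label{eq: def of c}
c(V) \ := \ \begin{cases} a/2 & \text{if $n$ is odd,}\\ \min\{a,\ (a+h-2)/2\} & \text{if $n$ is even.}\end{cases}
\end{equation}

\begin{mainthm}\label{thm C}
Let $S\subset\mathbb{A}^1_\QQ$ be an open subset containing $0$. Let $(X_z)_{z\in S}$ be a polarized smooth projective family over $\QQ$, with geometrically connected fibers of dimension $n$, large monodromy, and $a\geq 2$. Let $\tau$ be the transcendence degree of the field generated by the numbers $(2\pi i)^{-n/2}\int_\gamma\omega$, where $\gamma\in V(X_0)$ and $\omega\in H^n_{dR,prim}(X_0/\QQ)$. If $\tau<c(V)$, then $\Hg(X_{1/q})=G$ for all but finitely many integers $q$.
\end{mainthm}

All the points that we certify lie very near one special fiber. We do not obtain a set of certified points that is dense in the complex topology, nor do we treat families without such a fiber. In that generality the question of \cite{BBU} is not answered here.

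\subsection{The method of the proofs}

Earlier constructions of generic varieties over $\QQ$ control algebraic cycles or Galois representations. Terasoma \cite{Te85} proved the existence of complete intersections over $\QQ$ with middle Picard number one, and explicit surfaces of Picard number one were given by Shioda \cite{Sh81} and van Luijk \cite{vL07}. To pass from Galois representations to Hodge groups one has to know that Hodge classes are absolute. This is known for instance for curves and K3 surfaces, but not for hypersurfaces in general.

We work with periods, following a strategy of Andr\'e \cite[Ch.~IX]{An89} that rests on the work of Galochkin \cite{Ga74} and Bombieri \cite{Bo81}. Near $z=0$ the period matrix of a family factors as
\[
\Theta(z) \ = \ Y(z)\,\Theta(0),
\]
where $Y$ is a matrix of $G$-functions. For large $q$, every polynomial relation of bounded degree among the entries of $Y(1/q)$ comes from a relation among the functions themselves. No bound on the coefficients of the relation is required. This matters because we have no bound on the height of a hypothetical Hodge tensor.

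It is thus enough to turn a Hodge tensor at $1/q$ into a relation for $Y(1/q)$. The obstacle is explained in \cite[\S 1.3]{BBU}. A Hodge tensor that is not known to be absolute constrains only the Hodge flag, and this constraint may be lost when the unknown matrix $\Theta(0)$ is eliminated. In \cite{BBU} the obstacle is overcome by using many fibers at once, which is why no single fiber is certified.

Our observation is that the constraint on the flag of a single fiber can be strong enough. We show that a proper reductive subgroup of $G$ confines the flag to a subset of codimension at least $c(V)$ (Lemma \ref{lem: codim}). On the other hand, the normalized periods of the Fermat hypersurface depend on only $\lfloor (d-1)/2\rfloor$ Gamma values, whatever $n$ is. The first number exceeds the second except for plane cubics, quartic surfaces and cubic fourfolds, so a relation survives the elimination. In those three cases Hodge classes are known to be absolute, and this supplies the missing relation. The bounds are explicit because the expansion of the periods about the Fermat hypersurface can be written in closed form.

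\subsection{Consequences for algebraic cycles}

The following standard consequences of a large Hodge group are obtained in \cite[Theorems 1.1 and 1.2]{BBU} for dense sets of hypersurfaces, or sets of density one. Part (a) now holds for the particular equations of Theorem \ref{thm A}.

\begin{cor}
Let $F$ satisfy Condition (i) of Theorem \ref{thm B}, and let $X$ be the hypersurface $q\Phi+F=0$.
\begin{itemize}
\item[(a)] If $q$ satisfies Condition (ii), the Hodge conjecture holds for $X^m$ for all $m$ when $n$ is odd, and for all $m<\dim V$ when $n$ is even.
\item[(b)] For each prime $\ell$, the $\ell$-adic Mumford-Tate conjecture holds for $X$ for all but finitely many integers $q$.
\end{itemize}
\end{cor}

\begin{proof}
(a) The Hodge classes on $X^m$ are the invariants of $G$. In the stated range, classical invariant theory shows that they are generated by pullbacks of the hyperplane class $\lambda$ and of the component of the diagonal $\Delta_X$ in $H^n_{prim}\otimes H^n_{prim}$. That component is the algebraic class $[\Delta_X]-d^{-1}\sum_i\lambda^i\otimes\lambda^{n-i}$.

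(b) The Lie algebra of the geometric $\ell$-adic monodromy group of the pencil is perfect. By the theorem of Cadoret and Tamagawa \cite{CT12}, the Galois image at all but finitely many rational points is therefore open in the arithmetic monodromy group of the pencil. The identity component of its Zariski closure is then generated by $G_{\QQ_\ell}$ and the scalars. Now apply Theorem \ref{thm B}.
\end{proof}

\subsection{Organization of the paper}

In \S \ref{sec: G-functions} we prove the required statement about values of $G$-functions. In \S \ref{sec: relations} we construct a period relation at any fiber whose Hodge group is smaller than $G$. These two sections are independent of each other. Theorems \ref{thm B}, \ref{thm A} and \ref{thm C} are proved in \S\S \ref{sec: proof B}, \ref{sec: proof A} and \ref{sec: proof C}, respectively.

\section{Values of $G$-functions at small points}\label{sec: G-functions}

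\subsection{Definitions and statement}

For a complex matrix, $\|\cdot\|$ will denote the largest sum of the absolute values of the entries of a row. Let
\[
Y \ = \ \sum_{m\geq 0}Y_mz^m \ \in \ \Mat_b(\QQ[[z]]), \qquad Y_0=1.
\]
Given a real number $C\geq 2$ and an integer $s\geq 1$, we say that $Y$ is \emph{of type $(C,s)$} if:
\begin{itemize}
\item[(G1)] $\|Y_m\|\leq C^m$ for all $m$.
\item[(G2)] For each $m\geq 1$, the coefficients of $z^0,\ldots,z^m$ in $Y$ and $Y^{-1}$ have a common denominator $D_m\leq C^m$.
\item[(G3)] There is $T\in\ZZ[z]$ with $T(0)\neq 0$, $\deg T\leq s$ and $\|T\|\leq C$, such that the entries of $TY'Y^{-1}$ are polynomials of degree at most $s$.
\end{itemize}

Let $g$ be a $b\times b$ matrix of indeterminates, and let $\xi\in\QQ$ lie in the disc of convergence of $Y$. A \emph{relation} at $\xi$ is a polynomial in $\QQ[g]$ that vanishes at $Y(\xi)$. We call it \emph{functional} if it has the form $P(\xi,g)$, where $P\in\QQ[z,g]$ and $P(z,Y(z))=0$ identically.

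\begin{prop}\label{prop: G}
Let $Y$ be of type $(C,s)$. Let $\delta\geq 1$ be an integer and put $\mu=\binom{b^2+\delta}{\delta}$. If $q$ is an integer with
\[
|q| \ > \ C^{25s\mu^6},
\]
then every relation of degree at most $\delta$ at $1/q$ is functional.
\end{prop}

Results of this kind are classical (\cite{Ga74}, \cite{Bo81}, \cite{An89}), and the proof below is Siegel's method as used by Galochkin. We include it because we need the dependence on $C$, $s$ and $\delta$.

\subsection{Expansion about the point $1/q$}

Define $A_k=Y^{(k)}Y^{-1}/k!$, so that
\[
A(z,v) \ := \ Y(z+v)Y(z)^{-1} \ = \ \sum_{k\geq 0}A_k(z)v^k.
\]

\begin{lemma}\label{lem: transition}
Let $Y$ be of type $(C,s)$, let $q$ be an integer with $|q|\geq C^{10}$, and put $\xi=1/q$.
\begin{itemize}
\item[(a)] For $|z|\leq 1/(4C)$ the matrix $Y(z)$ is invertible, $\|Y(z)\|\leq 4/3$, and $\|Y(z)^{-1}\|\leq 3/2$.
\item[(b)] The entries of the $A_k$ are rational functions that are regular at $\xi$. For each $j\geq 1$, the matrices $A_k(\xi)$ with $k\leq 2j$ have a common denominator at most $|q|^{3sj}$.
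\end{itemize}
\end{lemma}

\begin{proof}
(a) By (G1) we have $\|Y(z)-1\|\leq 1/3$.

(b) The matrices $B_k=k!\,T^kA_k$ satisfy $B_{k+1}=TB_k'-kT'B_k+B_kB_1$. Hence $T^kA_k$ is a polynomial of degree at most $sk$. It can therefore be computed from the product $T^k\cdot(Y^{(k)}/k!)\cdot Y^{-1}$ modulo $z^{sk+1}$. For $k\leq 2j$ this shows that $D_{2(s+1)j}^2\,T^kA_k$ has integer coefficients. Since $|T(\xi)-T(0)|\leq C/|q|<1$, the integer $q^sT(\xi)$ is nonzero. A common denominator is thus
\[
D_{2(s+1)j}^2\,|q^sT(\xi)|^{2j} \ \leq \ C^{(4s+6)j}|q|^{2sj} \ \leq \ |q|^{3sj}. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop: G}}

Put $\xi=1/q$. Let $\mathcal{M}\subset\QQ[[z]]$ be the $\QQ[z]$-module spanned by the $\mu$ monomials of degree at most $\delta$ in the entries of $Y$. It is free, of some rank $\nu\leq\mu$. The space of polynomials of degree at most $\delta$ in $\QQ[g]$ maps onto $\mathcal{M}_\xi:=\mathcal{M}/(z-\xi)\mathcal{M}$, and the kernel consists of functional relations. So it suffices to show that the evaluation map $\mathcal{M}_\xi\to\CC$ is injective. Suppose that it is not. Its image then has dimension $r$ over $\QQ$, with $1\leq r\leq\nu-1$.

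Choose monomials $y_1,\ldots,y_\nu\in\mathcal{M}$ that give a basis of $\mathcal{M}_\xi$. By Nakayama's lemma they are a basis of the localization of $\mathcal{M}$ at $\xi$, which is stable under $d/dz$ by Lemma \ref{lem: transition}(b). Thus the $y_i$ satisfy a first order linear system over $\QQ(z)$ that is regular at $\xi$. They are linearly independent over $\QQ(z)$, and hence over $\CC(z)$, because their Taylor coefficients are rational.

Set $L=5s\mu^2$. Let $j$ be a large integer, and put
\[
N=Lj, \qquad M=\nu N-j.
\]
The symbols $O$, $o$ and $\ll$ below refer to $j\to\infty$, with all other data (including $q$) fixed.

\medskip
\emph{The auxiliary function.} We look for $p_1,\ldots,p_\nu\in\ZZ[z]$ of degree less than $N$, not all zero, such that $R=\sum p_iy_i$ vanishes to order at least $M$ at $0$. This is a system of $M$ linear equations in $\nu N$ unknowns. After multiplication by $D_M^\delta$, its coefficients are integers of absolute value at most $C^{(\delta+1)M}e^{o(j)}$. We have $\delta+1\leq\mu$ and $M/(\nu N-M)\leq \mu L$. Siegel's lemma therefore gives a solution $R(z)=P(z,Y(z))$, where $P\in\ZZ[z,g]$ has degree less than $N$ in $z$ and at most $\delta$ in $g$, and
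\begin{equation}\label{eq: Siegel}
\|P\| \ \leq \ C^{\mu^3L^2j}e^{o(j)}.
\end{equation}

\medskip
\emph{The zero estimate.} Write
\[
R\wedge R'\wedge\cdots\wedge R^{(\nu-1)} \ = \ \Delta\cdot y_1\wedge\cdots\wedge y_\nu, \qquad \Delta\in\QQ(z).
\]
Shidlovskii's lemma \cite[Ch.~3]{Sh89} states that there is a constant $c_0$, depending only on the $y_i$, such that $\Delta\neq 0$ whenever $R\neq0$ and $\mathrm{ord}_0R>(\nu-1)N+c_0$. This applies for large $j$. The function $\Delta$ is a polynomial of degree at most $\nu N+O(1)$ divided by a polynomial independent of $j$. By Cramer's rule, $\mathrm{ord}_0\Delta\geq M-O(1)$. Hence $t:=\mathrm{ord}_\xi\Delta\leq j+O(1)$.

The $t$-th derivative of the exterior product above does not vanish at $\xi$. By the Leibniz rule it is a sum of exterior products of the $R^{(k)}$ with $k\leq t+\nu-1$. So for large $j$, the classes of the $R^{(k)}$ with $k\leq 2j$ span $\mathcal{M}_\xi$. In particular, $r$ of the numbers $R^{(k)}(\xi)$ with $k\leq 2j$ are linearly independent over $\QQ$.

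\medskip
\emph{The estimates.} Let $P_k\in\QQ[g]$ be the coefficient of $v^k$ in $P(\xi+v,A(\xi,v)g)$. Then $P_k$ has degree at most $\delta$, and $P_k(Y(\xi))=R^{(k)}(\xi)/k!$. By Lemma \ref{lem: transition}(b), the $P_k$ with $k\leq 2j$ have a common denominator
\[
D \ \leq \ |q|^{N+3s\delta j}.
\]
By Lemma \ref{lem: transition}(a), we have $\|A(\xi,v)\|\leq 2$ for $|v|\leq 1/(8C)$. Cauchy's inequality gives, for $k\leq 2j$,
\[
\|P_k\| \ \ll \ \|P\|(8C)^{2j} \ \leq \ \|P\|\,|q|^j.
\]
We also have $|R(z)|\ll\|P\|$ for $|z|\leq 1/(4C)$. Apply the Schwarz lemma, and then Cauchy's inequality on the circle of radius $1/|q|$ about $\xi$. This gives
\[
|P_k(Y(\xi))| \ \ll \ \|P\|\,(8C/|q|)^M\,|q|^{2j}.
\]

\medskip
\emph{Conclusion.} The values at $Y(\xi)$ of the polynomials of degree at most $\delta$ in $\ZZ[g]$ form a free abelian group of rank $r$. Fix a basis of it. In this basis the number $DP_k(Y(\xi))$ has integer coordinates of size $O(D\|P_k\|)$. Taking $r$ independent such numbers, we get an integer matrix with nonzero determinant. Cramer's rule now yields
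\[
1 \ \ll \ D^r\,\bigl(\|P\|\,|q|^j\bigr)^{r-1}\,\|P\|\,(8C/|q|)^M\,|q|^{2j}.
\]
Put $\beta=\log C/\log|q|$, and note that $8C\leq C^4$. Take logarithms, divide by $j\log|q|$, and let $j\to\infty$. In view of Eq.~\eqref{eq: Siegel} we obtain
\begin{align*}
0 \ &\leq \ r(L+3s\delta)+r\mu^3L^2\beta+(r+1)+(\nu L-1)(4\beta-1)\\
&\leq \ -L+3s\delta\mu+\mu+1+2\mu^4L^2\beta\\
&\leq \ -L+3s\mu^2+2\mu^4L^2\beta.
\end{align*}
Here we used $r\leq\nu-1\leq\mu-1$ and $\delta\leq\mu-1$. As $L=5s\mu^2$, it follows that $\beta\geq 1/(25s\mu^6)$. This contradicts the hypothesis on $q$. \qed

\section{Period relations at a fiber with small Hodge group}\label{sec: relations}

\subsection{Definitions and statement}\label{sec: setting}

Let $S\subset\mathbb{A}^1_\QQ$ be an open subset containing $0$. Let $(X_z)_{z\in S}$ be a polarized smooth projective family over $\QQ$ with geometrically connected fibers of dimension $n$. Over a disc in $S(\CC)$ centered at $0$ we identify the spaces $V(X_z)$ with one space $V=\QQ^b$, with basis $\gamma_1,\ldots,\gamma_b$.

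Let $\omega_1,\ldots,\omega_b$ be sections over $S$ of the primitive algebraic de Rham cohomology, with $\omega_k$ a section of the step $F^{p_k}$ of the Hodge filtration. We assume that at $z=0$, for each $p$, those with $p_k\geq p$ form a basis of $F^p$. The same is then true wherever the $\omega_k$ are linearly independent. Taking $(1+i)\sqrt{\pi}$ as the square root of $2\pi i$, set
\[
\Theta(z) \ := \ (2\pi i)^{-n/2}\Bigl(\int_{\gamma_l}\omega_k(z)\Bigr)_{k,l}, \qquad Y(z) \ := \ \Theta(z)\Theta(0)^{-1}.
\]
The matrix $Y$ solves the Gauss-Manin system and $Y(0)=1$, so its Taylor coefficients are rational. Let $E\in GL_b(\QQ)$ be the matrix of the cup product in the basis dual to the $\gamma_l$. Comparison with the cup product in de Rham cohomology gives
\begin{equation}\label{eq: pairing}
\Theta(z)\,E\,\Theta(z)^{\mathsf T} \ = \ Q(z),
\end{equation}
where $Q$ has entries in $\QQ(z)$ and is regular on $S$.

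We assume that we are given a description of $\Theta(0)$ of the following kind.
\begin{itemize}
\item[(P)] There are a number field $K\subset\CC$, a closed subset $\mathcal{T}\subset\mathbb{A}^e_K$ of dimension at most $\tau$ defined by equations of degree at most $w$, and a polynomial map $\psi:\mathbb{A}^e_K\to\Mat_b$ over $K$ of degree at most $w$, such that $\Theta(0)\in\psi(\mathcal{T}(\CC))$.
\end{itemize}

\begin{prop}\label{prop: relation}
Assume (P), and that the family has large monodromy. Let $\xi$ be a rational point of the disc at which $\Theta(\xi)$ is invertible and $\Hg(X_\xi)\neq G$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $a\geq 2$ and $\tau<c(V)$.
\item[(b)] $a\geq 1$, $\tau\leq 1$, the Lie algebra of $G_\CC$ is simple, and all Hodge classes in tensor powers of $V(X_\xi)$ are absolute Hodge classes.
\end{itemize}
Then there is a relation at $\xi$ which is not functional and has degree at most
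\[
\delta \ := \ [K:\QQ]\,(2w+3)^{2b^2+e}.
\]
\end{prop}

\subsection{A lemma on reductive subgroups}

Let $\fg$ be the Lie algebra of $G_\CC$. When a semisimple operator with rational eigenvalues acts on a space $U$, we write $U=U^-\oplus U^0\oplus U^+$ for the decomposition according to the signs of the eigenvalues.

\begin{lemma}\label{lem: codim}
Assume $a\geq 2$. Let $\fh\subsetneq\fg$ be the Lie algebra of a reductive subgroup of $G_\CC$. Let $\eta\in\fh$ be semisimple with rational eigenvalues, such that $\dim V_\CC^+=a$. Then, for the action of $\mathrm{ad}\,\eta$,
\[
\dim\fg^--\dim\fh^- \ \geq \ c(V).
\]
\end{lemma}

\begin{proof}
We drop the subscript $\CC$. Choose an $\fh$-stable complement $\fm\neq 0$ to $\fh$ in $\fg$. As $\fg$ and $\fh$ are reductive, $\fm^+$ and $\fm^-$ have the same dimension $c$, and this is the number we have to bound.

\emph{Case 1: $\fm^0\neq 0$.} Take a nonzero $m\in\fm^0$. Since $[m,\fh^+]\subset\fm^+$, the rank of $\mathrm{ad}\,m$ on $\fg^+=\fh^+\oplus\fm^+$ is at most $2c$. We bound this rank from below. Note that $m$ preserves $V^+$, $V^0$ and $V^-$, and that $V^-$ is dual to $V^+$.

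Suppose that $n$ is odd. Then $V^0=0$, the action of $m$ on $V^+$ is nonzero, and under $\fg\simeq \mathrm{Sym}^2V$ we have $\fg^+\supset \mathrm{Sym}^2V^+$. If $m$ is a scalar on $V^+$, it is invertible on $\mathrm{Sym}^2V^+$. Otherwise, choose $x\in V^+$ with $x$ and $mx$ independent. The map
\[
V^+\to\mathrm{Sym}^2V^+, \qquad y \ \mapsto \ m(xy)=(mx)\,y+x\,(my)
\]
is injective. Indeed, an element of its kernel is divisible by $x$, while $m(x^2)=2x\,(mx)\neq 0$. In both cases $2c\geq a$.

Suppose that $n$ is even, and put $U=V^+\oplus V^0$. Under $\fg\simeq\bigwedge^2V$ we have $\fg^+\supset V^+\wedge U$. There are three possibilities.
\begin{itemize}
\item[-] $m$ vanishes on $V^+$. Its restriction to $V^0$ is then a nonzero skew-adjoint map, so it has rank at least $2$. The rank on $V^+\otimes V^0$ is at least $2a$.
\item[-] $m$ is a nonzero scalar $\lambda$ on $V^+$. Its $(-\lambda)$-eigenspace in $V^0$ is isotropic, so it has dimension at most $h/2$. The rank on $V^+\wedge U$ is at least $\binom{a}{2}+ah/2\geq a+h-1$.
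\item[-] There is $x\in V^+$ with $x$ and $mx$ independent. For $y\in U$, the image of $m(x\wedge y)$ in $\bigwedge^2(U/\CC x)$ is $mx\wedge y$. So the rank is at least $\dim U-2=a+h-2$.
\end{itemize}
Hence $2c\geq\min\{2a,a+h-2\}$.

\emph{Case 2: $\fm^0=0$.} Now $\dim\fm=2c$, and $\fh\supset\fg^0$ contains a Cartan subalgebra of $\fg$. So $\fm$ is a sum of root spaces, for a set of roots that is stable under change of sign. Fix a root $\alpha$ of $\fm$. If $\alpha$ is the sum of two roots, at least one of them is a root of $\fm$, because $\fh$ is a subalgebra. The unordered pairs of roots with sum $\alpha$ are disjoint, and they do not contain $\pm\alpha$. If there are $k$ such pairs, then $2c\geq k+2$.

Let $r$ be the rank of $\fg$. In the usual coordinates, and up to signs, we have the decompositions
\[
e_i+e_j=(e_i\pm e_l)+(e_j\mp e_l),\qquad e_i=(e_i\pm e_l)+(\mp e_l),\qquad 2e_i=(e_i+e_l)+(e_i-e_l).
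\]
They give $k\geq 2r-4$, $k\geq 2r-2$ and $k\geq r-1$, respectively. For odd $n$ we have $r=a\geq 2$, and $2c\geq\min\{2r-2,r+1\}\geq a$. For even $n$ the roots $2e_i$ do not occur, and $2c\geq 2r-2\geq 2a+h-3\geq a+h-2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: relation}}

Let $H=\Hg(X_\xi)$, and let $\fh$ be its complexified Lie algebra, a subspace of $\Mat_b(\CC)$ defined over $\QQ$. Put
\[
\mathcal{P} \ := \ \{\rho\in\Mat_b(\CC) \, : \, \rho E\rho^{\mathsf T}=Q(\xi)\}.
\]
This variety is defined over $\QQ$ and contains $\Theta(\xi)$. It is a right torsor under the full isometry group $\widehat G$ of $E$, so it has the same dimension as $G$. On $\mathcal{P}$, inversion is given by the linear formula $\rho^{-1}=E\rho^{\mathsf T}Q(\xi)^{-1}$. We first find a constructible subset $Z\subset\mathcal{P}$ with
\begin{equation}\label{eq: Z}
\Theta(\xi)\in Z \qquad\text{and}\qquad \dim Z+\tau \ < \ \dim G.
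\end{equation}

\medskip
\emph{The set $Z$ in Case (a).} Let $J$ be the diagonal matrix with entries $n/2-p_k$, and let $\fn\subset\Mat_b(\CC)$ be the sum of the eigenspaces of $\mathrm{ad}\,J$ with positive eigenvalue. To a semisimple operator with rational eigenvalues we attach the flag formed by the sums of its eigenspaces with eigenvalue at least $t$, as $t$ varies. The set $J+\fn$ consists of the conjugates of $J$ that have the same flag $\mathcal{F}$ as $J$. Define
\[
Z \ := \ \{\rho\in\mathcal{P} \, : \, \rho\eta\rho^{-1}\in J+\fn \ \text{ for some } \eta\in\fh\}.
\]
The matrix $\Theta(\xi)$ carries the Hodge filtration of $V_\CC$ to $\mathcal{F}$. Taking $\eta=\eta_{X_\xi}$, we see that it lies in $Z$.

The map $\rho\mapsto\rho^{-1}\mathcal{F}$ sends $\mathcal{P}$ onto one $\widehat G(\CC)$-orbit of flags, and all its fibers have the same dimension. It sends $Z$ into the set of flags of those $\eta\in\fh$ that are conjugate to $J$ in $GL_b(\CC)$. Such elements $\eta$ form finitely many $H(\CC)$-conjugacy classes. Indeed, each can be conjugated into the Lie algebra of a fixed maximal torus of $H_\CC$, which contains only finitely many elements with given eigenvalues.

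The stabilizer in $\fg$ of the flag of $\eta$ is $\fg^0\oplus\fg^+$. So the orbits of this flag under $H(\CC)$ and $\widehat G(\CC)$ have dimensions $\dim\fh^-$ and $\dim\fg^-$. By Lemma \ref{lem: codim}, the codimension of $Z$ in $\mathcal{P}$ is at least $c(V)>\tau$.

\medskip
\emph{The set $Z$ in Case (b).} Since $H$ is reductive and $V$ is a self-dual representation of $H$, the algebra $\fh$ is the annihilator of all Hodge classes in tensor powers of $V$. These classes are absolute and $X_\xi$ is defined over $\QQ$, so the complex span of their de Rham components is stable under $\mathrm{Aut}(\CC)$. Hence its annihilator $\fh'=\Theta(\xi)\fh\Theta(\xi)^{-1}$ is defined over $\QQ$. Set
\[
Z \ := \ \{\rho\in\mathcal{P} \, : \, \rho\fh\rho^{-1}\subset\fh'\}.
\]
This is the translate by $\Theta(\xi)$ of the normalizer of $\fh$ in $\widehat G(\CC)$. We have $\fh\neq 0$ because $a\geq 1$, and $\fg$ is simple. So the normalizer of $\fh$ in $\fg$ is a proper subalgebra. The only simple Lie algebra with a subalgebra of codimension one is $\mathfrak{sl}_2$, and in that case $\fh$ is a Cartan subalgebra and is its own normalizer. Thus $Z$ has codimension at least $2>\tau$.

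\medskip
\emph{Elimination.} In both cases, let $W_1$ be the Zariski closure of
\[
\{g\in\Mat_b(\CC) \, : \, g\,\psi(t)\in Z \ \text{ for some } t\in\mathcal{T}(\CC)\}.
\]
It contains $Y(\xi)$, by (P). Every $g$ in the displayed set has the form $\rho\,\psi(t)^{-1}$ with $\rho\in Z$. By Eq.~\eqref{eq: Z}, therefore, $\dim W_1<\dim G$.

Define the degree of an affine algebraic set to be the sum of the degrees of its irreducible components. We use three standard facts \cite{He83}. A subset of $\mathbb{A}^m$ defined by equations of degree at most $k$ has degree at most $k^m$. The closure of a linear projection of an algebraic set has degree at most that of the set. An algebraic set of degree at most $k$ is the common zero set of polynomials of degree at most $k$.

In Case (a), the displayed set is the projection of the set of triples $(g,t,\eta)\in\Mat_b\times\mathcal{T}\times\fh$ for which $\rho=g\psi(t)$ satisfies
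\[
\rho E\rho^{\mathsf T}=Q(\xi), \qquad \rho\,\eta\,E\rho^{\mathsf T}Q(\xi)^{-1}\in J+\fn.
\]
These are equations over $K$ of degree at most $2w+3$, in $2b^2+e$ variables. In Case (b) the variable $\eta$ is absent, and the second condition is replaced by $\rho\,\eta_i\,E\rho^{\mathsf T}Q(\xi)^{-1}\in\fh'$ for a rational basis $(\eta_i)$ of $\fh$. In both cases $W_1$ is defined over $K$ and has degree at most $(2w+3)^{2b^2+e}$.

The union $W$ of the Galois conjugates of $W_1$ is defined over $\QQ$. It has degree at most $\delta$ and dimension less than $\dim G$. So it does not contain the set
\[
\mathcal{O} \ := \ \Theta(\xi)\,G(\CC)\,\Theta(0)^{-1}.
\]
Hence there is a polynomial $P_0\in\QQ[g]$ of degree at most $\delta$ that vanishes on $W$ but not on all of $\mathcal{O}$. It is a relation at $\xi$.

Suppose that $P_0=P(\xi,g)$ with $P(z,Y(z))=0$ identically. Analytic continuation along loops in $S(\CC)$ gives $P_0(\Theta(\xi)\gamma\Theta(0)^{-1})=0$ for every $\gamma$ in the monodromy group. As the monodromy is large, $P_0$ vanishes on $\mathcal{O}$, a contradiction. So $P_0$ is not functional. \qed

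\section{Proof of Theorem \ref{thm B}}\label{sec: proof B}

\subsection{Setup}

Put $F_z=\Phi+zF$, let $X_z$ be the hypersurface $F_z=0$, and let $S\subset\mathbb{A}^1_\QQ$ be the locus where $X_z$ is smooth. Condition (i) forces $F\neq0$, so $\|F\|\geq 1$. The set $S(\CC)$ contains the disc $|z|<1/\|F\|$. Indeed, at a point with $|x_i|=\max_j|x_j|=1$ we have $|\partial_i\Phi|=d$ and $|\partial_iF|\leq d\|F\|$.

We recall Griffiths' description of the primitive cohomology \cite{Gr69}. Let $\mathcal{S}_k$ be the space of forms of degree $kd-n-2$ over $\QQ$, and put $\Omega=\sum_i(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_{n+1}$. For $U\in\mathcal{S}_k$, the class
\[
[U]_k \ := \ (k-1)!\,\Res\frac{U\,\Omega}{F_z^k}
\]
is a section of $F^{n+1-k}$ over $S$. For $k\geq 1$ and any form $U$ of the appropriate degree, we have
\begin{equation}\label{eq: reduction}
[U\,\partial_iF_z]_{k+1} \ = \ [\partial_iU]_k.
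\end{equation}

Let $I$ be the set of $\alpha\in\{1,\ldots,d-1\}^{n+2}$ such that $|\alpha|:=\sum\alpha_i$ is divisible by $d$. For $\alpha\in I$ put $k(\alpha)=|\alpha|/d$, so that $1\leq k(\alpha)\leq n+1$. Write $x^{\alpha-1}=\prod x_i^{\alpha_i-1}$ and
\[
\omega_\alpha \ := \ [x^{\alpha-1}]_{k(\alpha)}.
\]
At $z=0$ these classes form a basis adapted to the Hodge filtration. We are thus in the setting of \S \ref{sec: setting}, with
\[
b \ = \ |I| \ = \ \frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}.
\]
Set $B=d^{n+2}\geq 27$. An element of $I$ is determined by $n+1$ of its coordinates, so $b\leq B/3$.

\subsection{The type of the matrix $Y$}

\begin{lemma}\label{lem: type}
The matrix $Y$ is of type $(C,s)$, with $C=(2\|F\|)^{B^3}$ and $s=B^2$.
\end{lemma}

\begin{proof}
\emph{The Taylor coefficients.} At $z=0$, Eq.~\eqref{eq: reduction} says that multiplying $x^{\beta-1}$ by $x_i^d$, and raising the pole order by one, multiplies its class by $\beta_i/d$. It also shows that the class is zero if some $\beta_i$ is divisible by $d$. Write the periods of $\omega_\alpha$ as integrals over fixed tubes around cycles of $X_0$, and expand $F_z^{-k}$ in powers of $z$. We find
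\begin{equation}\label{eq: expansion}
(Y_m)_{\alpha,\alpha'} \ = \ \frac{(-1)^m}{m!}\sum_{l\in\ZZ_{\geq 0}^{n+2}}\bigl(\text{coefficient of $x^{\alpha'+dl-\alpha}$ in $F^m$}\bigr)\prod_i\Bigl(\frac{\alpha_i'}{d}\Bigr)_{l_i},
\end{equation}
where $(y)_l=y(y+1)\cdots(y+l-1)$. In each nonzero term $|l|=m+k(\alpha)-k(\alpha')$, which lies between $m-n$ and $m+n$.

The product in Eq.~\eqref{eq: expansion} is at most $\prod l_i!\leq(m+n)!$. So for $m\geq1$,
\[
\|Y_m\| \ \leq \ \|F\|^m\,\frac{(m+n)!}{m!} \ \leq \ \bigl((n+1)!\,\|F\|\bigr)^m,
\]
which gives (G1). Next, $d^{2l_i}(\alpha_i'/d)_{l_i}/l_i!$ is an integer. Also, for every prime power $u\leq m$ we have $\lfloor m/u\rfloor-\sum_i\lfloor l_i/u\rfloor\leq 2n+2$. By Legendre's formula, the denominator of $\prod l_i!/m!$ divides $\mathrm{lcm}(1,\ldots,m)^{2n+2}$. Therefore $Y_0,\ldots,Y_m$ have the common denominator
\begin{equation}\label{eq: denominators}
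D_m' \ := \ \bigl(d^m\,\mathrm{lcm}(1,\ldots,m)\bigr)^{2n+2} \ \leq \ (3d)^{(2n+2)m}.
\end{equation}
Here we used $\mathrm{lcm}(1,\ldots,m)\leq 3^m$ \cite{Ha72}.

\emph{The differential equation.} Define an endomorphism $\Lambda_k(z)$ of $\mathcal{S}_k\otimes\QQ[z]$ on monomials as follows. A monomial with all exponents at most $d-2$ is fixed. Any other monomial can be written as $Ux_i^{d-1}$ with $i$ minimal, and it is sent to
\[
U\,\partial_iF_z \ = \ d\,Ux_i^{d-1}+z\,U\,\partial_iF.
\]
Put $T=\prod_{k=1}^{n+2}\det\Lambda_k$. Then $T(0)$ is a power of $d$, and
\begin{equation}\label{eq: T}
T(dz)/T(0) \ \in \ 1+z\ZZ[z],
\end{equation}
where $T(dz)$ is the value of $T$ at $d$ times $z$. We have
\[
\sum_{k=1}^{n+2}\dim\mathcal{S}_k \ = \ \sum_{k=1}^{n+2}\binom{kd-1}{n+1} \ \leq \ \binom{(n+2)d}{n+2} \ \leq \ (3d)^{n+2} \ \leq \ s.
\]
Hence $\deg T\leq s$ and $\|T\|\leq(2d\|F\|)^s\leq C$.

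For a monomial $U\in\mathcal{S}_k$, Eq.~\eqref{eq: reduction} shows that $[\Lambda_kU]_k$ is either one of the $\omega_\alpha$ or the class of an element of $\mathcal{S}_{k-1}$. (For $k=1$ only the first case occurs.) Inverting $\Lambda_k$ by Cramer's rule and arguing by induction on $k$, we obtain the following. For any $U\in\mathcal{S}_k$, the class $\prod_{j\leq k}\det\Lambda_j\cdot[U]_k$ is a combination of the $\omega_\alpha$ whose coefficients are polynomials of degree at most $\sum_{j\leq k}\dim\mathcal{S}_j$. The derivative of $\omega_\alpha$ is $-[x^{\alpha-1}F]_{k(\alpha)+1}$, and $k(\alpha)+1\leq n+2$. This proves (G3).

\emph{The inverse.} By Eq.~\eqref{eq: pairing}, the function $\phi=(\det Y)^{-2}$ lies in $\QQ(z)$. We have $\phi(0)=1$ and $\phi'/\phi=-2\,\mathrm{tr}(Y'Y^{-1})$, so the finite zeros and poles of $\phi$ are roots of $T$. By Eq.~\eqref{eq: T}, the function $\phi(dz)$ is then a product of factors $(1-\lambda z)^{\pm1}$ with $\lambda$ an algebraic integer. It therefore lies in $1+z\ZZ[[z]]$. Since $\sqrt{1+4u}\in\ZZ[[u]]$, we get $1/\det Y(4dz)\in\ZZ[[z]]$.

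Now write $Y^{-1}$ as the adjugate of $Y$ divided by $\det Y$, and use Eq.~\eqref{eq: denominators}. We see that (G2) holds with
\[
D_m \ = \ (D_m')^b\,(4d)^m \ \leq \ (4d)^{(2n+3)bm} \ \leq \ 2^{B^3m}. \qedhere
\]
\end{proof}

\subsection{The periods of the Fermat hypersurface}

\begin{lemma}\label{lem: Fermat}
Condition (P) holds with $[K:\QQ]\leq 2d$, $e=d-1$, $w=n+2$ and $\tau=\lfloor(d-1)/2\rfloor$.
\end{lemma}

\begin{proof}
Let $K$ be the field of $4d$-th roots of unity. We use the classical formula
\begin{equation}\label{eq: Gamma}
\int_\gamma\omega_\alpha(0) \ \in \ K\cdot\frac{1}{\pi}\prod_{i=0}^{n+1}\Gamma(\alpha_i/d) \qquad (\gamma\in V);
\end{equation}
see \cite[\S 7]{De82}. For the reader's convenience we recall where it comes from. On the chart $x_0=1$, the class $\omega_\alpha(0)$ is a rational multiple of the class of $x^{\alpha-1}dx_1\cdots dx_{n+1}/d\Phi$. The space $V$ is spanned by the translates of Pham's cycle in this chart \cite{Ph65}. The integrals over these cycles are Dirichlet integrals, and lie in $K\cdot\prod_{i\geq1}\Gamma(\alpha_i/d)/\Gamma(k(\alpha)-\alpha_0/d)$. The reflection formula then gives Eq.~\eqref{eq: Gamma}.

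Let $\mathcal{T}\subset\mathbb{A}^{d-1}_K$ be defined by
\[
t_j\,t_{d-j}\,\sin(\pi j/d) \ = \ 1 \qquad (1\leq j\leq d-1).
\]
It has dimension $\lfloor(d-1)/2\rfloor$ and contains the point $t_j=\Gamma(j/d)/\sqrt\pi$. By Eq.~\eqref{eq: Gamma}, each entry in row $\alpha$ of $\Theta(0)$ is an element of $K$ times the value of $\prod_it_{\alpha_i}$ at this point. These monomials, with these coefficients, define $\psi$.
\end{proof}

\subsection{Comparison with $c(V)$}

\begin{lemma}\label{lem: cases}
For $\tau=\lfloor(d-1)/2\rfloor$ and any $\xi\in S(\QQ)$, one of Conditions (a) and (b) of Proposition \ref{prop: relation} holds.
\end{lemma}

\begin{proof}
Suppose first that $(n,d)$ is $(1,3)$, $(2,4)$ or $(4,3)$. Then $a=\tau=1$, and $G_\CC$ is $SL_2$, $SO_{21}$ or $SO_{22}$. Hodge classes on abelian varieties are absolute \cite{De82}. The same holds for powers of K3 surfaces and of cubic fourfolds, whose motives are cut out of abelian varieties \cite[\S 7]{An96}. So (b) holds.

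In the other cases we verify (a), using Eq.~\eqref{eq: def of c}. Let $n$ be odd, so that $c(V)=b/4$. If $n=1$ and $d\geq4$, then $b=(d-1)(d-2)$. This gives $c(V)=3/2>1$ for $d=4$, and $c(V)>(d-1)/2$ for $d\geq5$. If $n\geq 3$, then $b\geq 5(d-1)$, and again $c(V)>(d-1)/2$.

Let $n$ be even. We have $(a+h-2)/2\geq(b-4)/4$. This exceeds $(d-1)/2$, because $b\geq 7(d-1)$ when $d\geq 4$, and $b\geq 22$ when $d=3$ and $n\geq 4$. It remains to see that $a>\tau$. Here $a=a(n,d)$ is the number of $\alpha\in I$ with $k(\alpha)\leq n/2$. Appending a pair $(j,d-j)$ to $\alpha$ shows that
\[
a(n+2,d) \ \geq \ (d-1)\,a(n,d).
\]
Now $a(2,d)=\binom{d-1}{3}>(d-1)/2$ for $d\geq 5$, while $a(2,4)=a(4,3)=1$. The inequality $a>\tau$ follows in all remaining cases.

Finally, for either parity of $n$, we have $a\geq c(V)>\tau\geq 1$, so that $a\geq2$.
\end{proof}

\subsection{End of the proof}

By Lemma \ref{lem: Fermat}, the number $\delta$ of Proposition \ref{prop: relation} satisfies
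\[
\delta+1 \ \leq \ 2d\,(2n+7)^{2b^2+d}+1 \ \leq \ 2^{B^3}.
\]
Hence $\mu=\binom{b^2+\delta}{\delta}\leq(\delta+1)^{b^2}\leq 2^{B^5/9}$. With $C$ and $s$ as in Lemma \ref{lem: type}, we have
\[
B^3\cdot 25s\mu^6 \ \leq \ 25B^5\,2^{2B^5/3} \ < \ 2^{B^5} \ = \ \kappa.
\]
So Condition (ii) of Theorem \ref{thm B} implies $|q|>C^{25s\mu^6}$.

Put $\xi=1/q$. The hypersurface $X_\xi$ is the one in the theorem. It is smooth because $|\xi|<1/\|F\|$, and $\Theta(\xi)$ is invertible by Lemma \ref{lem: transition}(a). By Proposition \ref{prop: G}, every relation of degree at most $\delta$ at $\xi$ is functional. By Proposition \ref{prop: relation} and Lemma \ref{lem: cases}, this forces $\Hg(X_\xi)=G$. \qed

\section{Proof of Theorem \ref{thm A}}\label{sec: proof A}

Let $u=\sum_{i=0}^{n+1}2^{(d-1)i}x_i$ and $F=u^d$. Then $2\|F\|\leq 2^{d^2(n+2)}\leq 2^B$, and $B\,2^{B^5}\leq 2^{d^{5n+11}}$. So the bound on $q$ in Theorem \ref{thm A} implies Condition (ii) of Theorem \ref{thm B}. It remains to check Condition (i). Let $f$ be the restriction of $\Phi$ to the affine hyperplane $u=1$ in $\CC^{n+2}$. The part of $X_z$ where $u\neq 0$ is the level set $f=-z$.

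\subsection{The critical points of $f$}

\begin{lemma}
The leading form $\Phi|_{u=0}$ of $f$ has an isolated critical point. The critical points of $f$ are nondegenerate, and the values of $f$ at them are distinct.
\end{lemma}

\begin{proof}
The nonzero points at which $d\Phi$ is proportional to $du$ are given by $x_i=t\,\zeta_i2^i$, where $t\neq 0$ and $\zeta_i^{d-1}=1$. At such a point
\[
u=t\,\sigma_\zeta, \qquad \Phi=t^d\sigma_\zeta, \qquad\text{where}\quad \sigma_\zeta:=\sum_i\zeta_i2^{di}.
\]
The last term of $\sigma_\zeta$ dominates the others, so $\sigma_\zeta\neq 0$. This proves the first assertion.

Distinct $(d-1)$-th roots of unity differ by at least $4/(d-1)>2/(2^d-1)$. Looking at the last index at which two tuples differ, we see that $\zeta\mapsto\sigma_\zeta$ is injective. On $u=1$ we have $t=1/\sigma_\zeta$ and $f=\sigma_\zeta^{1-d}$. Two tuples therefore give the same critical value only if they are proportional, and $f$ has $(d-1)^{n+1}$ distinct critical values. By B\'ezout's theorem this is also the number of its critical points counted with multiplicity. The second assertion follows.
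\end{proof}

\subsection{The monodromy group}

By the lemma, after rescaling the variables and the values, $f$ is a morsification of its leading form. Its vanishing cycles span the middle homology of a smooth level set, and up to sign they form a single orbit of the monodromy group \cite[\S\S 2--3]{AGV}. This homology maps onto the primitive homology $V$ of $X_z$. Thus $V$ is spanned by a single orbit of vanishing cycles, and the monodromy group contains the corresponding Picard-Lefschetz transformations.

By Deligne's theorem on groups of this kind \cite[\S 4.4]{De80}, the representation $V$ is absolutely irreducible. Moreover, the Zariski closure of the monodromy group is the symplectic group if $n$ is odd, and is either finite or the orthogonal group if $n$ is even.

Suppose that $n$ is even and the group is finite. The invariant quadratic form is unique up to a scalar, so the intersection form is definite. But $(n,d)\neq(2,3)$ gives $nd/2\geq n+2$, so there are elements of $I$ with $k(\alpha)=n/2$ and with $k(\alpha)=n/2+1$. Two adjacent primitive Hodge numbers are then nonzero, and the form is indefinite by the Hodge-Riemann relations. This contradiction shows that the monodromy is large. Theorem \ref{thm A} now follows from Theorem \ref{thm B}. \qed

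\section{Proof of Theorem \ref{thm C}}\label{sec: proof C}

Removing finitely many nonzero points from $S$ does not change the monodromy group. So we may assume that sections $\omega_k$ as in \S \ref{sec: setting} exist. By Andr\'e's theorem \cite[Ch.~V, Appendix]{An89}, the power series solutions with rational coefficients of a Gauss-Manin system over $\QQ$ are $G$-functions. This applies to the entries of $Y$. By Eq.~\eqref{eq: pairing} we have $Y^{-1}=Q(0)Y^{\mathsf T}Q(z)^{-1}$, so the entries of $Y^{-1}$ are $G$-functions as well. Hence $Y$ is of type $(C,s)$ for some $C$ and $s$.

Let $\mathcal{T}$ be the Zariski closure over $\QQ$ of the point $\Theta(0)$ in $\Mat_b$. It has dimension $\tau$. So (P) holds with $K=\QQ$, with $\psi$ the identity, and with some $w$. Condition (a) of Proposition \ref{prop: relation} holds by hypothesis, and the resulting $\delta$ does not depend on $\xi$. For all sufficiently large $|q|$, the matrix $\Theta(1/q)$ is invertible, and by Proposition \ref{prop: G} every relation of degree at most $\delta$ at $1/q$ is functional. Proposition \ref{prop: relation} then gives $\Hg(X_{1/q})=G$. \qed

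\end{document}
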